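# Sharp local decay and Strichartz estimates for Schrödinger equations with recurrent time-dependent potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Soffer and Wu proved $L^2_t$ local decay for scattering states of quasi-periodic potentials in dimensions $n\ge8$. They assume that the potential decays faster than $|x|^{-6}$, and use a weight $\langle x\rangle^{-\eta}$ with $\eta>3/2$. We prove local decay and the endpoint Strichartz estimate for $n\ge6$, decay $|x|^{-2-\epsilon}$, weight $|x|^{-1}$, and any uniformly recurrent time dependence. No smallness, regularity or spectral assumption is needed. For $n=5$ we prove the corresponding $L^q_t$ estimates for $q\ge4$. The dimension, the exponent $4$, the decay exponent and the weight are all sharp. For arbitrary time dependence in dimensions $n\ge5$, we give a necessary and sufficient condition for local decay.

## 1. Introduction

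Let $n\ge3$ and consider
$$i\partial_tu=-\Delta u+V(t,x)u,\qquad V\text{ real and measurable},\quad |V(t,x)|\le C\langle x\rangle^{-\sigma},\quad \sigma>2. \tag{1}$$
Write $S(t)=e^{it\Delta}$, and $\|\cdot\|$ for the $L^2$ norm. A *$V$-solution* is a function $u\in C(\mathbb R;L^2)$ satisfying Duhamel's formula for (1). The Dyson series gives exactly one for each initial datum, and inner products of solutions are constant in time.

A solution *scatters* at $\pm\infty$ if $S(-t)u(t)$ converges in $L^2$ as $t\to\pm\infty$. It is a *bound state* if
$$\lim_{R\to\infty}\ \sup_t\|u(t)\|_{L^2(|x|>R)}=0 .$$
Let $B(V)$ be the space of bound states. For $2\le q\le\infty$ put
$$\|g\|_{Y_q}=\big\||x|^{-2/q}g\big\|+\|g\|_{L^r},\qquad \frac2q+\frac nr=\frac n2 .$$
We study the combined local decay and Strichartz estimate
$$\|u\|_{L^q(\mathbb R;Y_q)}\le C\|u\|\qquad\text{for all $V$-solutions }u\perp B(V). \tag{D$_q$}$$

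### Previous results

Soffer and Wu [SW, Theorem 1.1] treat finite sums of continuous time-periodic potentials with $\sigma>6$. For $n\ge8$, $\eta>3/2$ and $2\le p<\infty$, they prove that scattering solutions satisfy
$$\|\langle x\rangle^{-\eta}u\|_{L^p([t_0,\infty);L^2)}\lesssim\|u\| .$$
For $5\le n\le7$, their local decay and Strichartz estimates need an additional localization hypothesis on the non-scattering states $\psi$. One version is $\sup_t\|\langle x\rangle^\delta\psi(t)\|<\infty$ with $\delta>3/2$. Wu, Zhang and Zhou [WZZ] adapted this method to $\Delta^2$.

For a single period, Goldberg [G] proved Strichartz estimates for complex $V\in L^{n/2}_xL^\infty_t$ under spectral hypotheses. He removed those hypotheses for $n\ge7$ when $V$ is real and $\|V(\cdot,x)\|_{H^s(\mathbb T)}\lesssim\langle x\rangle^{-\sigma}$, with $s>1/2$ and $\sigma>2$. Perturbative results for time-dependent potentials are in [RS, B].

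To my knowledge, the best unconditional results for large potentials were thus $n\ge8$ in the quasi-periodic case and $n\ge7$ in the periodic case.

### New results

The *hull* $\Omega(V)$ is the weak-$*$ closure in $L^\infty(\mathbb R^{1+n})$ of the translates $V_s=V(\cdot+s,\cdot)$. It is compact and metrizable, and its elements obey the bound in (1). We call $V$ *uniformly recurrent* if $V\in\Omega(W)$ for every $W\in\Omega(V)$.

This holds whenever $s\mapsto\int V_s\varphi$ is Bohr almost periodic for each $\varphi\in L^1(\mathbb R^{1+n})$. Indeed, if $V_{t_k}\to W$, Bochner's criterion makes the convergence $\int V_{t_k+s}\varphi\to\int W_s\varphi$ uniform in $s$. Taking $s=-t_k$ gives $W_{-t_k}\to V$. So the class contains the potentials of [SW], all almost periodic potentials, and finite sums of bounded measurable periodic potentials. It also contains potentials switched according to a uniformly recurrent word, such as the Fibonacci or Thue–Morse word.

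Put $q_5=4$, and $q_n=2$ for $n\ge6$.

**Theorem 1.** *Let $n\ge5$, and let $V$ satisfy (1) and be uniformly recurrent. Then $B(V)$ is finite-dimensional, and (D$_q$) holds for all $q_n\le q\le\infty$. A solution scatters at $+\infty$ if and only if it is orthogonal to $B(V)$, and likewise at $-\infty$.*

In particular, for $n\ge6$ every scattering solution satisfies
$$\int_{\mathbb R}\Big(\big\||x|^{-1}u(t)\big\|^2+\|u(t)\|_{L^{2n/(n-2)}}^2\Big)dt\le C\|u(0)\|^2 .$$

Theorem 1 follows from a characterization that makes no assumption on the time dependence.

**Theorem 2.** *Let $n\ge5$ and let $V$ satisfy (1). Then $\dim B(V)\le\dim B(W)<\infty$ for all $W\in\Omega(V)$, and the following are equivalent.*

1. *$\dim B(W)=\dim B(V)$ for all $W\in\Omega(V)$.*
2. *(D$_q$) holds for all $q_n\le q\le\infty$.*
3. *There are $\eta\ge1$ and $q\in[2,\infty)$ such that $\|\langle x\rangle^{-\eta}u\|_{L^qL^2}\lesssim\|u\|$ for all $u\perp B(V)$.*

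*If they hold, the solutions that scatter in either time direction are exactly those orthogonal to $B(V)$.*

Throughout, $R,\rho\in\{1,2,4,\dots\}$. Put $A_1=\{|x|\le1\}$ and $A_R=\{R/2<|x|\le R\}$ for $R\ge2$, and write
$$\|g\|_{A_R}=\|g\|_{L^2(A_R)},\qquad \beta=\frac n2-2 .$$
Let $\mathcal N(W)$ be the space of *non-radiating solutions*. These are the measurable $\phi$ with $\sup_{t,R}R^\beta\|\phi(t)\|_{A_R}<\infty$ such that, for all $t$,
$$\phi(t)=-i\int_{-\infty}^tS(t-s)(W\phi)(s)\,ds=i\int_t^\infty S(t-s)(W\phi)(s)\,ds . \tag{2}$$
The integrals converge in $\mathcal S'$ by Lemma 2(a) below. For $n\ge5$ we will see that $\mathcal N(W)=B(W)$. For $n=3,4$ the definition also admits threshold resonances.

**Theorem 3.** *Let $n\ge3$ and let $V$ satisfy (1). Suppose that $\dim\mathcal N(W)\le\dim B(V)<\infty$ for all $W\in\Omega(V)$, and that $\sup_t\|\langle x\rangle\psi(t)\|<\infty$ for all $\psi\in B(V)$. Then (D$_q$) holds for all $2\le q\le\infty$, and the scattering solutions are exactly those orthogonal to $B(V)$.*

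For $n=5$ and uniformly recurrent $V$, the first hypothesis is automatic. In dimensions $3$ and $4$ our result is only conditional. The next theorem shows that some condition is needed there.

**Theorem 4 (sharpness).** *The estimate $\|u\|_{L^q(\mathbb R;L^2(A_1))}\lesssim\|u\|$ for $u\perp B(V)$ fails for a time-independent real potential in each of the following cases:*

- *$V\in C_c^\infty$, with $n\in\{3,5\}$ and $q<4$, or with $n=4$ and $q<\infty$;*
- *$V$ smooth and $O(\langle x\rangle^{-2})$, for any prescribed $n\ge3$ and $q<\infty$.*

*Moreover, even for $V=0$, the weight $|x|^{-2/q}$ cannot be replaced by $\langle x\rangle^{-\eta}$ with $0\le\eta<2/q$.*

### Method and credit

The decomposition (8) into free incoming and outgoing waves plus a remainder is the starting point of [SW], and goes back to Enss [E]. Conic cutoffs similar to ours appear in [WZZ]. Tao [T] used both Duhamel formulas to obtain compactness in dimensions $n\ge5$.

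We show that the remainder is given by a kernel that is integrable in time. We then argue by compactness on the hull, in the spirit of Favard's theory and the limit operator method [RRS]. This reduces the problem to pairing a free wave with a bound state. For $n=6$ the size estimate for that pairing diverges logarithmically, and we use a paraproduct argument of Coifman–Meyer type.

We use the Kato–Yajima estimate [KY], valid for $n\ge3$:
$$\big\||x|^{\alpha-1}|D|^\alpha S(t)f\big\|_{L^2L^2}\lesssim\|f\|,\qquad 0\le\alpha<\tfrac12 . \tag{3}$$
With Hölder's inequality and the Strichartz estimates of [KT], it gives
$$\|S(t)f\|_{L^qY_q}\lesssim\|f\|,\qquad 2\le q\le\infty. \tag{4}$$

## 2. An incoming/outgoing Green function

We may assume $2<\sigma<3$. Fix $\theta\in(0,1]$ with $\theta+\beta>0$, and put
$$q=2/\theta,\qquad \gamma=\tfrac17\min(\sigma-2,\ \theta,\ \theta+\beta),\qquad \ell(\tau)=\langle\tau\rangle^{-1-\gamma},\qquad \|g\|_{(a)}=\|\langle x\rangle^{-a}g\| .$$
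Then $\|W(t)g\|_{(a-\sigma)}\lesssim\|g\|_{(a)}$, uniformly in $W\in\Omega(V)$.

Partition $\mathbb R^n\setminus\{0\}$ into finitely many measurable cones $\Gamma_\nu$, with unit vectors $e_\nu$ such that $\big|x/|x|-e_\nu\big|\le1/10$ on $\Gamma_\nu$. Choose $m_\nu^\pm$ smooth away from $0$ and homogeneous of degree $0$, with
$$m_\nu^++m_\nu^-=1,\qquad \pm\,\xi\cdot e_\nu\ge-|\xi|/2\ \text{ on }\operatorname{supp}m_\nu^\pm .$$
Set $P^\pm=\sum_\nu1_{\Gamma_\nu}m_\nu^\pm(D)$. Then $P^++P^-=I$, and (4) also holds for $P^\pm S(t)$. Define
$$K(\tau)=\begin{cases}-iP^-S(\tau),&\tau>0,\\ \ \ \,iP^+S(\tau),&\tau<0,\end{cases}\qquad (KF)(t)=\int_{\mathbb R}K(t-s)F(s)\,ds .$$

**Lemma 1.** *The kernel of $K(\tau)$ satisfies $|K(\tau;x,y)|\lesssim|\tau|^{-n/2}$. If $x\ne0$ and $|y|\le|x|/10$, then*
$$|\partial_\tau^j\partial_y^\alpha K(\tau;x,y)|\lesssim(|\tau|+|x|^2)^{-(n+|\alpha|)/2-j}\qquad(\tau\neq0),$$
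*and $K(\cdot\,;x,y)$ extends continuously across $\tau=0$.*

*Proof.* For $x\in\Gamma_\nu$, $z=x-y$ and $\pm\tau>0$, the kernel is the oscillatory integral
$$\mp i(2\pi)^{-n}\int m_\nu^\mp(\xi)\,e^{i(z\cdot\xi-\tau|\xi|^2)}\,d\xi .$$
For the first bound, scale to $|\tau|=1$. Write $m_\nu^\mp$ as an integrable function plus a function with all derivatives bounded. The first part has a bounded integral. So does the second, by completing the square and integrating by parts outside the unit ball about the stationary point.

Now let $|y|\le|x|/10$. Then $z=|x|(e_\nu+e')$ with $|e'|\le1/5$. Hence $\pm z\cdot\xi\le\frac78|z||\xi|$ on $\operatorname{supp}m_\nu^\mp$, and there
$$|z-2\tau\xi|^2\ge\tfrac18\big(|z|^2+4\tau^2|\xi|^2\big).$$
Insert a Littlewood–Paley partition $1=\sum_{\lambda\in2^{\mathbb Z}}\chi(\xi/\lambda)$. By non-stationary phase, the differentiated piece at frequency $\lambda$ is
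$$O_N\big(\lambda^{n+|\alpha|+2j}(1+\lambda|x|+\lambda^2|\tau|)^{-N}\big).$$
Summing over $\lambda$ gives the second bound. The sum converges uniformly in $\tau$, so the jump at $\tau=0$ is a multiple of $\sum_\lambda\lambda^n\check\chi(\lambda z)$. This sum telescopes to $0$ because $z\ne0$. ∎

Lemma 1 gives
$$\|1_{A_R}K(\tau)1_{A_\rho}\|_{L^2\to L^2}\lesssim\Lambda_{R\rho}(\tau):=\Big(\frac{R\rho}{R^2+R\rho+|\tau|}\Big)^{n/2}. \tag{5}$$
For $\rho\le R/32$, use the second kernel bound and the Hilbert–Schmidt norm. Otherwise use the first kernel bound and $L^2$-boundedness.

With $L=R^2+R\rho$ we have $\Lambda_{R\rho}=(R\rho/L)^{n/2}(1+|\tau|/L)^{-n/2}$ and
$$L(R\rho/L)^{n/2}\approx\rho^2\min\{R/\rho,\ (R/\rho)^{-\beta}\}.$$
Therefore, for every $a\in[-\beta,1]$,
$$\|\Lambda_{R\rho}\|_{L^1}\lesssim\rho^2(R/\rho)^a,\qquad \Lambda_{R\rho}(\tau)\lesssim(R\rho)^{2\gamma}\rho^2(R/\rho)^a\,\ell(\tau). \tag{6}$$

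**Lemma 2.**

*(a) For $\varphi\in\mathcal S(\mathbb R^n)$,*
$$\|K(\tau)F\|_{(\theta-\gamma)}\lesssim\ell(\tau)\|F\|_{(\theta-\sigma)},\qquad |\langle S(\tau)F,\varphi\rangle|\le C_\varphi\,\ell(\tau)\|F\|_{(1-\sigma)} .$$

*(b) Suppose $\sup_{k,s}\|F_k(s)\|_{(\theta-\sigma)}<\infty$ and $F_k\to0$ in distributions. Then for every $t$,*
$$\|KF_k(t)\|_{(\theta-\gamma)}\to0,\qquad \Big\|\int_0^tS(t-s)F_k(s)\,ds\Big\|_{(1)}\to0 .$$

*(c) $\|KF\|_{L^qY_q}\lesssim\|\langle x\rangle^{\sigma-\theta}F\|_{L^qL^2}$.*

*Proof.* (a) Take $a=\theta-4\gamma$ in (6). The $(R,\rho)$ block of the weighted operator has norm
$$\lesssim R^{-\gamma}\rho^{2-\sigma+6\gamma}\ell(\tau)\le(R\rho)^{-\gamma}\ell(\tau),$$
which is summable. The second bound follows by summing over $\rho$, using
$$\|S(-\tau)\varphi\|_{A_\rho}\lesssim_\varphi\min\{1,(\rho/\langle\tau\rangle)^{n/2}\}\le\rho^{1+\gamma}\ell(\tau).$$

(b) For both operators the block bounds are summable, so it suffices to treat one block. The times with $|t-s|<\delta$ or $|t-s|>1/\delta$ contribute $o(1)$ as $\delta\to0$, uniformly in $k$. What remains is an integral operator with a bounded kernel on bounded sets. It is Hilbert–Schmidt, so it maps weakly null sequences to norm null sequences.

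(c) It suffices to prove $\|KF\|_{L^qY_q}\lesssim\rho^{2-\theta}\|F\|_{L^qL^2}$ for $F$ supported in $\mathbb R\times A_\rho$, since $\sum_\rho\rho^{2-\sigma}<\infty$.

First consider $|t-s|\le\rho^2$. On an interval $I$ of length $\rho^2$, Minkowski's inequality and (4) bound the $L^q(I;Y_q)$ norm of this part by
$$C\int_{3I}\|F(s)\|\,ds\lesssim\rho^{2-\theta}\|F\|_{L^q(3I;L^2)} .$$
Sum the $q$-th powers over a partition of $\mathbb R$ into such intervals.

For $|\tau|>\rho^2$ and $|y|\le\rho$, Lemma 1 gives $|K(\tau;x,y)|\lesssim(|\tau|+|x|^2)^{-n/2}$ for all $x$. Hence
$$\|K(\tau)F(s)\|_{Y_q}\lesssim|\tau|^{-n/4-\theta/2}\rho^{n/2}\|F(s)\| .$$
Since $\theta+\beta>0$, the coefficient has integral $O(\rho^{2-\theta})$ over $|\tau|>\rho^2$. Young's inequality finishes the proof. ∎

Let $u$ be a $W$-solution, with $W\in\Omega(V)$. By Duhamel's formula and Lemma 2(a), $S(-t)u(t)$ has weak limits $u_\pm$ as $t\to\pm\infty$. They satisfy $\|u_\pm\|\le\|u\|$, and in $\mathcal S'$
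$$u(t)=S(t)u_--i\int_{-\infty}^tS(t-s)Wu\,ds=S(t)u_++i\int_t^\infty S(t-s)Wu\,ds . \tag{7}$$
Apply $P^\pm$ to Duhamel's formula based at time $s_0$, let $s_0\to\pm\infty$, and add the two results. This gives
$$u=u^0+w,\qquad u^0(t)=P^-S(t)u_-+P^+S(t)u_+,\qquad w=K(Wu). \tag{8}$$
This decomposition commutes with time translation. We write
$$g_u(t)=\|w(t)\|_{(\theta)},\qquad e_u(t)=\|u^0(t)\|_{(\theta)}+\sum_\pm\|S(t)u_\pm\|_{(\theta)} .$$
The function $g_u$ is bounded and continuous, and $\|e_u\|_{L^q}\lesssim\|u\|$ by (4).

## 3. Non-radiating solutions

**Lemma 3.** *If $\phi=K(W\phi)$ and $M=\sup_t\|\phi(t)\|_{(1)}<\infty$, then $\sup_t\|\phi(t)\|_{A_R}\lesssim MR^{-\beta}$.*

*Proof.* Suppose $\sup_t\|\phi(t)\|_{A_R}\lesssim MR^a$ for some $a\in[-\beta,1]$. This is true for $a=1$. Put $a'=\max\{a-(\sigma-2)/2,\,-\beta\}$. By (5) and (6),
$$\|\phi(t)\|_{A_R}\lesssim M\sum_\rho(R/\rho)^{a'}\rho^{2-\sigma+a}\lesssim MR^{a'} .$$
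Finitely many such steps reach $a=-\beta$. ∎

If $\psi\in B(W)$, then $\langle\psi(t),S(t)\varphi\rangle\to0$ as $|t|\to\infty$ for every $\varphi\in L^2$. So $\psi_\pm=0$ and $\psi=K(W\psi)$. Lemma 3 gives
$$\sup_t\|\psi(t)\|_{A_R}\lesssim R^{-\beta}\|\psi\|, \tag{9}$$
uniformly in $W\in\Omega(V)$. With (7), this shows $B(W)\subset\mathcal N(W)$.

If $n\ge5$, then $\beta>0$. Each $\phi\in\mathcal N(W)$ is then bounded in $L^2$ and uniformly localized, and (2) implies Duhamel's formula. Hence
$$\mathcal N(W)=B(W)\qquad(n\ge5). \tag{10}$$

**Lemma 4.** *Let $W_k\to W$ in $\Omega(V)$ and $T_k\to\infty$. Let $u_k=u_k^0+w_k$ be $W_k$-solutions with*
$$\sup_k\sup_{|t|\le T_k}g_{u_k}(t)<\infty,\qquad \int_{|t|>T_k}\ell\,g_{u_k}\,dt+\int_{\mathbb R}\ell\,e_{u_k}\,dt\to0 .$$
*Then there is $\phi\in\mathcal N(W)$ such that, along a subsequence, $\|w_k(t)-\phi(t)\|_{(\theta-\gamma)}\to0$ for every $t$.*

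*Proof.* Put $F_k=1_{|t|\le T_k}W_kw_k$. Then $\langle x\rangle^{\sigma-\theta}F_k$ is bounded in $L^\infty L^2$, so along a subsequence $F_k$ has a weak-$*$ limit $F$. Since $\ell(t-s)\le C_t\,\ell(s)$, the hypotheses give
$$\int\ell(t-s)\,\|(W_ku_k-F_k)(s)\|_{(\theta-\sigma)}\,ds\to0\qquad\text{for every }t. \tag{11}$$
By (8) and Lemma 2(a),(b), $w_k(t)\to\phi(t):=KF(t)$ in $\|\cdot\|_{(\theta-\gamma)}$ for every $t$. Also $\sup_t\|\phi(t)\|_{(\theta)}<\infty$.

By dominated convergence, $w_k\to\phi$ in $L^1_{\rm loc}(\mathbb R^{1+n})$. Since $W_k\to W$ weak-$*$, it follows that $F=W\phi$. Lemma 3 now gives the size bound required of elements of $\mathcal N(W)$.

Pass to a further subsequence with $e_{u_k}(t)\to0$ for a.e. $t$. For such $t$, we pass to the limit in (7), using (11) and Lemma 2(a), and obtain (2). Each of the three expressions in (2), tested against $\varphi\in\mathcal S$, pairs the bounded function $F$ with a translate of an integrable function. So each is continuous in $t$, and (2) holds for all $t$. ∎

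We record one consequence.

**Corollary 5.** *Let $W_k\to W$ in $\Omega(V)$, and let $\psi_k\in B(W_k)$ satisfy $\sup_{k,t}\|\psi_k(t)\|_{A_R}\lesssim R^{-\theta}$. Then there is $\psi\in\mathcal N(W)$ such that, along a subsequence, $\|\langle x\rangle^{\theta-\gamma}(\psi_k(t)-\psi(t))\|\to0$ for every $t$. In particular, $\psi_k(t)\to\psi(t)$ in $L^2$.*

*Proof.* Here $e_{\psi_k}=0$ and $w_k=\psi_k$. Lemma 4 gives convergence on each $A_R$, and the assumed bound controls the tails. ∎

## 4. The main estimate

**Proposition 6.** *Suppose $B(V)$ has a finite orthonormal basis $\psi^1,\dots,\psi^d$, possibly empty, with $\sup_t\|\psi^j(t)\|_{A_R}\lesssim R^{-\theta}$. Suppose also that $\dim\mathcal N(W)\le d$ for all $W\in\Omega(V)$. Then every $V$-solution $u\perp B(V)$ satisfies*
$$\|u\|_{L^qY_q}\lesssim\|u\|+\sum_{j=1}^d\big\|\langle u^0(t),\psi^j(t)\rangle\big\|_{L^q_t}.$$

*Proof.* Put $E_u(t)=e_u(t)+\sum_j|\langle u^0(t),\psi^j(t)\rangle|$.

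**Step 1: a pointwise inequality.** We claim that for every $\delta>0$ there is an integer $T\ge1$ such that, for all $u\perp B(V)$ and all $t$,
$$g_u(t)\le\delta\sum_{m\in\mathbb Z}\ell(m)\sup_{|s-t-mT|\le T}g_u(s)+T\,(\ell*E_u)(t). \tag{12}$$

Suppose not. For each $k$, choose a solution and a time $t_k$ violating (12) with $T=k$. Translate by $t_k$ and normalize. We obtain $V_{t_k}$-solutions $u_k$, orthogonal to $\psi_k^j=\psi^j(\cdot+t_k)$, with
$$g_{u_k}(0)=1,\qquad \sum_m\ell(m)\sup_{|s-mk|\le k}g_{u_k}(s)\le\frac1\delta,\qquad \int\ell\,\Big(e_{u_k}+\sum_j|\langle u_k^0,\psi_k^j\rangle|\Big)dt\le\frac1k .$$
In particular, $g_{u_k}\le1/\delta$ on $[-k,k]$, and
$$\int_{|s|>k}\ell\,g_{u_k}\,ds\le\sum_{m\ne0}k\,\ell(mk)\sup_{|s-mk|\le k}g_{u_k}(s)\lesssim k^{-\gamma}/\delta .$$

Pass to a subsequence with $V_{t_k}\to W$. Lemma 4 gives $\phi\in\mathcal N(W)$ with $w_k(t)\to\phi(t)$ in $\|\cdot\|_{(\theta-\gamma)}$. Hence $\|\phi(0)\|_{(\theta)}=1$.

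By Corollary 5, we may also assume that $\psi_k^j(t)\to\tilde\psi^j(t)$ in the dual weighted norm, with $\tilde\psi^j\in\mathcal N(W)$. The $\tilde\psi^j(t)$ are orthonormal for each $t$. Since $\dim\mathcal N(W)\le d$, we have $\phi=\sum_jc_j\tilde\psi^j$ with constants $c_j$. For every $t$, orthogonality of $u_k$ and $\psi_k^j$ gives
$$c_j=\lim_k\langle w_k(t),\psi_k^j(t)\rangle=-\lim_k\langle u_k^0(t),\psi_k^j(t)\rangle .$$
The last pairing tends to $0$ in $L^1_{\rm loc}(\mathbb R)$. So $\phi=0$, a contradiction.

**Step 2: summation.** Choose $\delta$ with $3\delta\sum_m\ell(m)\le1/2$, and fix the corresponding $T$. Let $G_i$ and $H_i$ be the suprema of $g_u$ and of $\ell*E_u$ on $[iT,(i+1)T]$. Then (12) gives
$$G\le c*G+TH,\qquad c\ge0,\quad \sum_ic_i\le\tfrac12 .$$
Because $G$ is bounded, iteration yields $G\le T\sum_{N\ge0}c^{*N}*H$. Hence
$$\sum_iG_i^q\le(2T)^q\sum_iH_i^q .$$
We have $(\ell*E_u)(t)\le C_T(\ell*E_u)(t')$ whenever $|t-t'|\le T$. It follows that
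$$\|g_u\|_{L^q}\lesssim\|\ell*E_u\|_{L^q}\lesssim\|E_u\|_{L^q}.$$
Thus $\|\langle x\rangle^{-\theta}u\|_{L^qL^2}\lesssim\|E_u\|_{L^q}$. To conclude, apply (4) to $u^0$ and Lemma 2(c) to $w=K(Vu)$. ∎

## 5. Pairing a free wave with a bound state

**Proposition 7.** *Let $n\ge5$, let $\psi\in B(V)$ with $\|\psi\|=1$, and let $\Gamma\subset\mathbb R^n$ be measurable. Then*
$$\big\|\langle1_\Gamma S(t)f,\psi(t)\rangle\big\|_{L_t^{q_n}}\lesssim\|f\| .$$

Write $v(t)=S(t)f$.

*Proof for $n\ge7$.* Here $\beta>1$, so (9) gives $\sup_t\|\langle x\rangle\psi(t)\|<\infty$. Apply (3) with $\alpha=0$. ∎

*Proof for $n=5$.* By (9), the pairing is bounded by a constant times
$$\sum_RR^{-1/2}\min\{\|f\|,\ R\|v(t)\|_{(1)}\}\lesssim\big(\|f\|\,\|v(t)\|_{(1)}\big)^{1/2}.$$
By (3), the $L^4_t$ norm of the right side is $O(\|f\|)$. ∎

For $n=6$ we need an estimate in the time variable. For a kernel $\kappa$ on $\mathbb R$ and $s>0$, write $\kappa_s=s^{-1}\kappa(\cdot/s)$. Put
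$$a(\lambda)=\min\{|\lambda|^{1/2},|\lambda|^{-1/8}\}.$$

**Lemma 8.** *Let $\kappa$ be Lipschitz, with $|\kappa(\tau)|+\langle\tau\rangle|\kappa'(\tau)|\lesssim\langle\tau\rangle^{-3}$. Let $\|\mu\|_{L^\infty}\lesssim1$ and $b_s=\kappa_s*\mu$. Then for $h\in L^2(\mathbb R)$,*
$$\int_0^\infty\|a(sD_t)(b_sh)\|^2\,\frac{ds}s\lesssim\|h\|^2 .$$

*Proof.* Let $p$ be the Gaussian with $\hat p(\lambda)=e^{-\lambda^2}$ and integral $1$. Split $h=(h-p_s*h)+p_s*h$.

We have $|b_s|+s|\partial_tb_s|\lesssim1$. By interpolation and duality, multiplication by $b_s$ is uniformly bounded for the norm $\|\langle sD_t\rangle^{-1/8}\cdot\|$. Since $a(\lambda)\lesssim\langle\lambda\rangle^{-1/8}$, Plancherel's theorem bounds the contribution of $h-p_s*h$ by
$$C\int|\hat h(\lambda)|^2\int_0^\infty\langle s\lambda\rangle^{-1/4}\big|1-e^{-s^2\lambda^2}\big|^2\,\frac{ds}s\,d\lambda\lesssim\|h\|^2 .$$

It remains to treat $z(s,t)=b_s(t)\,(p_s*h)(t)$. We first show
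$$\int_0^\infty\big(\|s\partial_tz\|^2+\|s\partial_sz\|^2\big)\frac{ds}s\lesssim\|h\|^2 . \tag{13}$$
When the derivative falls on $p_s*h$, use $|b_s|\lesssim1$ and Plancherel's theorem. Otherwise we obtain $(\zeta_s*\mu)(p_s*h)$, with $\zeta=\kappa'$ or $\zeta=-(\tau\kappa)'$. In both cases $\int\zeta=0$ and $|\zeta|\lesssim\langle\tau\rangle^{-3}$, so $\int|\hat\zeta(\lambda)|^2\,d\lambda/|\lambda|\lesssim1$.

The measure $d\nu=|\zeta_s*\mu|^2\,dt\,ds/s$ satisfies $\nu(I\times(0,|I|))\lesssim|I|$ for every interval $I$. Indeed, Plancherel's theorem handles $\mu1_{3I}$, and on $I$ we have
$$|\zeta_s*(\mu1_{\mathbb R\setminus3I})|\lesssim(s/|I|)^2 .$$
For any measure with this property, Carleson's embedding theorem [S, Ch. II, §2] states that $\int|p_s*h|^2\,d\nu\lesssim\|h\|^2$. This proves (13).

Let $Z(s)$ be the Fourier transform of $z(s,\cdot)$ at frequency $\lambda$. By (13), for a.e. $\lambda$ the function $Z$ is locally absolutely continuous and $\int_0^\infty s|Z|^2ds<\infty$. Integration by parts gives $\int_0^\infty|Z|^2ds\le2\int_0^\infty s|Z||Z'|\,ds$. Multiplying by $|\lambda|$,
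$$\int_0^\infty|s\lambda|\,|Z|^2\,\frac{ds}s\le\int_0^\infty\big(|s\lambda Z|^2+|sZ'|^2\big)\frac{ds}s .$$
Integrate in $\lambda$, and use (13) together with $a(s\lambda)^2\le|s\lambda|$. ∎

*Proof of Proposition 7 for $n=6$.*

**Step 1: the leading part of $\psi$.** Put $\epsilon=\sigma-2\in(0,1)$ and $F=V\psi$, so that $\psi=KF$. By (9),
$$\|F(s)\|_{A_\rho}\lesssim\rho^{-3-\epsilon},\qquad \|F(s)\|_{L^1(A_\rho)}\lesssim\rho^{-\epsilon}.$$
Hence $\mu(s)=\int F(s,y)\,dy$ is bounded. Define
$$\Psi(t,x)=1_{|x|>1}\int K(t-s;x,0)\,\mu(s)\,ds .$$
We claim that
$$\sup_t\|\psi(t)-\Psi(t)\|_{A_R}\lesssim R^{-1-\epsilon}. \tag{14}$$
This is clear for $R<32$. For $R\ge32$, decompose $F=\sum_\rho1_{A_\rho}F$ in the formulas for both $\psi$ and $\Psi$.

- If $\rho\le R/32$, Lemma 1 gives $\int|K(\tau;x,y)-K(\tau;x,0)|\,d\tau\lesssim\rho R^{-5}$ for $x\in A_R$ and $y\in A_\rho$. The contribution to (14) is $O(\rho^{1-\epsilon}R^{-2})$.
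- If $\rho>R/32$, the contribution to $\|\Psi\|_{A_R}$ is $O(R^{-1}\rho^{-\epsilon})$, by Lemma 1. The contribution to $\|\psi\|_{A_R}$ is $O(R\rho^{-2-\epsilon})$, by (6) with exponent $1$.

Summing over $\rho$ proves (14). So $\langle x\rangle(\psi-\Psi)\in L^\infty L^2$, and (3) handles the pairing with $\psi-\Psi$.

**Step 2: the pairing with $\Psi$.** For $|\omega|=1$ put $\kappa^\omega(\tau)=K(\tau;\omega,0)$. By Lemma 1, it satisfies the hypotheses of Lemma 8 uniformly in $\omega$. Let $b_s^\omega=\kappa_s^\omega*\mu$. By scaling,
$$\Psi(t,r\omega)=r^{-4}\,b^\omega_{r^2}(t)\qquad(r>1).$$

By density, assume $\hat f\in C_c^\infty(\mathbb R^6\setminus\{0\})$. Let $h\in C_c(\mathbb R)$ and write $x=r\omega$. Plancherel's theorem in $t$ and the Cauchy–Schwarz inequality give
$$\Big|\int\langle1_\Gamma v(t),\Psi(t)\rangle\,\overline{h(t)}\,dt\Big|^2\le\int r^{-2}\big\|a(r^2D_t)^{-1}v(\cdot,x)\big\|_{L^2_t}^2\,dx\ \cdot\int r^{-6}\big\|a(r^2D_t)(b^\omega_{r^2}h)\big\|_{L^2_t}^2\,dx .$$
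Since $r^{-6}dx=d\omega\,dr/r$, Lemma 8 bounds the second factor by $C\|h\|^2$.

For the first factor, use $1/a(\lambda)\le|\lambda|^{-1/2}+|\lambda|^{1/8}$ and $|D_t|^\alpha v=|D|^{2\alpha}v$. It is at most a constant times
$$\big\||x|^{-2}|D|^{-1}v\big\|_{L^2L^2}^2+\big\||x|^{-3/4}|D|^{1/4}v\big\|_{L^2L^2}^2 .$$
The second term is $O(\|f\|^2)$ by (3) with $\alpha=1/4$. For the first, use Hardy's inequality $\||x|^{-2}g\|\le\||x|^{-1}\nabla g\|$ on $\mathbb R^6$. Then apply (3) with $\alpha=0$ to the Riesz transforms of $f$. Taking the supremum over $\|h\|\le1$ completes the proof. ∎

## 6. Proofs of Theorems 1–3

By Hölder's inequality and conservation of the $L^2$ norm, (D$_q$) implies (D$_{\tilde q}$) for all $\tilde q\ge q$.

Also, a solution $u$ that scatters at $\pm\infty$ is orthogonal to every bound state $\psi$, because
$$\langle u,\psi\rangle=\lim_{t\to\pm\infty}\langle S(t)u_\pm,\psi(t)\rangle=0 .$$

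**Proof of Theorem 2.** Take $\theta=2/q_n$. Then $\theta\le\beta$, so by (9), Corollary 5 applies to every sequence of normalized bound states.

Consequently no $B(W)$ contains an infinite orthonormal sequence. Let $\psi^1,\dots,\psi^d$ be an orthonormal basis of $B(V)$, and let $V_{t_k}\to W$. By Corollary 5 and (10), a subsequence of $\psi_k^j=\psi^j(\cdot+t_k)$ converges to orthonormal elements $\tilde\psi^j$ of $B(W)$. Hence $\dim B(W)\ge d$.

*1 ⇒ 2.* By (9) and (10), Proposition 6 applies. The function $u^0$ is a finite sum of terms $1_{\Gamma_\nu}S(t)m_\nu^\pm(D)u_\pm$. So Proposition 7 bounds the pairings by $C\|u\|$, and (D$_{q_n}$) follows.

*2 ⇒ 3.* This is immediate.

*3 ⇒ 1.* Suppose $V_{t_k}\to W$ and $\dim B(W)>d$. With the notation above, choose a unit vector $\phi\in B(W)$ orthogonal to all the $\tilde\psi^j$. Let $v_k$ be the $V_{t_k}$-solution with $v_k(0)=\phi(0)$. Duhamel's formula gives
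$$\|(v_k-\phi)(t)\|_{(1)}\le C\Big|\int_0^t\|(v_k-\phi)(s)\|_{(1)}\,ds\Big|+\Big\|\int_0^tS(t-s)(V_{t_k}-W)\phi\,ds\Big\|_{(1)} .$$
The last term is $O(|t|)$, and it tends to $0$ for each $t$ by Lemma 2(b). By Gronwall's inequality, $\|(v_k-\phi)(t)\|_{(1)}\to0$ for each $t$.

Since $\langle v_k,\psi_k^j\rangle\to0$, the solutions
$$u_k=v_k-\sum_j\langle v_k,\psi_k^j\rangle\,\psi_k^j$$
have the same limit. Each $u_k$ is a translate of a $V$-solution orthogonal to $B(V)$, and $\|u_k\|\le1$. Condition 3 and Fatou's lemma give $\|\phi(\cdot)\|_{(\eta)}\in L^q(\mathbb R)$. But a nonzero bound state has $\inf_t\|\phi(t)\|_{(\eta)}>0$, a contradiction.

*Scattering.* Assume condition 2, and let $u\perp B(V)$. By (5),
$$\|w(t)\|\lesssim\sum_{R,\rho}\rho^{-\sigma}\big(\Lambda_{R\rho}*\|u(\cdot)\|_{A_\rho}\big)(t).$$
Each term is the convolution of an $L^{q_n'}$ function with an $L^{q_n}$ function, so it tends to $0$ as $|t|\to\infty$. By (6) with exponent $-\gamma$, the terms are dominated by the summable family $\rho^{2-\sigma+\gamma}R^{-\gamma}\|u\|$. Hence $\|w(t)\|\to0$.

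If $f$ is supported in $A_\rho$, then as $t\to\pm\infty$,
$$\|P^\mp S(t)f\|\lesssim\sum_R\Lambda_{R\rho}(t)\,\|f\|\to0 .$$
By density, $P^\mp S(t)f\to0$ for all $f\in L^2$. Therefore
$$u(t)-S(t)u_\pm=w(t)+P^\mp S(t)(u_\mp-u_\pm)\to0\qquad(t\to\pm\infty).\qquad∎$$

**Proof of Theorem 1.** If $W\in\Omega(V)$, then $V\in\Omega(W)$. Apply the first assertion of Theorem 2 to both $V$ and $W$. This gives $\dim B(V)=\dim B(W)$, which is condition 1. ∎

**Proof of Theorem 3.** Apply Proposition 6 with $\theta=1$. We have $|\langle u^0(t),\psi^j(t)\rangle|\lesssim\|u^0(t)\|_{(1)}$, so (4) gives (D$_2$). For $u\perp B(V)$ it follows that $|x|Vu\in L^2L^2$. By the dual of (3), $\int_0^tS(-s)Vu\,ds$ converges in $L^2$ as $t\to\pm\infty$. So $u$ scatters. ∎

## 7. Proof of Theorem 4

Fix $b\in\mathbb R$, and choose a smooth $\varphi>0$ equal to $|x|^{-n/2-b}$ for $|x|\ge1$. Put $V=\Delta\varphi/\varphi$ and $H=-\Delta+V$. For $|x|\ge1$, the potential is a constant multiple of $|x|^{-2}$. The constant vanishes when $b=\beta$.

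We have
$$\langle Hg,g\rangle=\|\nabla g-g\nabla\varphi/\varphi\|^2 .$$
So $H\ge0$ and $\ker H=\mathbb C\varphi\cap L^2$. Since $V$ is smooth and $|x|V\to0$, there are no positive eigenvalues [K]. By the RAGE theorem [ReS, Theorem XI.115], the initial data of bound states form the closed span of the eigenfunctions. Thus $B(V)$ is identified with $\ker H$.

Let $g=\chi(x/R)\varphi$ with $R$ large, where $0\le\chi\in C_c^\infty$ is constant on the unit ball. For $k\ge1$, the function $H^kg$ is supported in $\{|x|\ge R\}$. By scaling, $\|H^kg\|\lesssim_kR^{-2k-b}$. Taylor's formula therefore gives, for every $N\ge1$,
$$\|e^{-itH}g-g\|_{A_1}\lesssim_N(|t|/R^2)^NR^{-b}. \tag{15}$$
For fixed $\delta>0$ and $|t|\le R^{2-\delta}$, this is smaller than any negative power of $R$.

*Case $b>0$.* Take $\chi\not\equiv0$ vanishing on the unit ball. Put
$$f=g-c_R\varphi,\qquad c_R=\langle g,\varphi\rangle/\|\varphi\|^2\approx R^{-2b}.$$
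Then $f\perp\ker H$ and $\|f\|\lesssim R^{-b}$. By (15), $\|e^{-itH}f\|_{A_1}\gtrsim R^{-2b}$ for $|t|\le R^{2-\delta}$. The estimate in Theorem 4 would force
$$R^{(2-\delta)/q-2b}\lesssim R^{-b}$$
for every $\delta>0$, and hence $q\ge2/b$. For $n=5$ and $b=\beta=1/2$, this says $q\ge4$, with $V\in C_c^\infty$. For any $n$ and any finite $q$, choosing $0<b<2/q$ gives the example with $V=O(\langle x\rangle^{-2})$.

*Case $n\in\{3,4\}$ and $b=\beta$.* Now $V\in C_c^\infty$ and $\ker H=\{0\}$. Take $\chi=1$ on the unit ball. By (15),
$$\|e^{-itH}g\|_{L^q(\mathbb R;L^2(A_1))}\gtrsim R^{(2-\delta)/q}.$$
On the other hand, $\|g\|\lesssim R^{1/2}$ for $n=3$, and $\|g\|\lesssim(\log R)^{1/2}$ for $n=4$. This excludes $q<4$ when $n=3$, and every finite $q$ when $n=4$.

*The weight.* Let $V=0$, let $f$ be a Gaussian, and put $f_R=R^{-n/2}f(\cdot/R)$. Then $\|f_R\|=\|f\|$, while scaling gives
$$\|\langle x\rangle^{-\eta}S(t)f_R\|_{L^qL^2}\gtrsim R^{2/q-\eta}.$$
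This is unbounded when $\eta<2/q$. ∎
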